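\documentclass{article}
\usepackage{amsmath,amssymb,amsfonts}
\usepackage[letterpaper,top=3cm,bottom=3.25cm,left=2.75cm,right=2.75cm]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{definition}{Definition}
\newtheorem{example}{Example}
\newtheorem{remark}{Remark}
\newcommand{\proof}{\noindent{\bf Proof}\ }
\newcommand{\qed}{\hfill$\diamondsuit$\medskip}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\wt}{\mathrm{wt}}
\newcommand{\C}{\mathcal{C}}

\begin{document}

\title{Efficiently Decodable Lattices Meeting the\\ Minkowski--Hlawka Bound from Code Decompositions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Chains of nested codes are used to build lattices that are dense and can be decoded from worst-case errors in polynomial time. For every $\varepsilon>0$, a randomized construction is given whose minimum distance is at least $1-\varepsilon$ times the Minkowski--Hlawka bound. It is list decodable up to $(1-\varepsilon)/\sqrt{\e}$ of its minimum distance, which exceeds the packing radius for small $\varepsilon$. A deterministic version loses a factor of $\sqrt{\e}$ in minimum distance and keeps the decoding radius. Earlier efficiently decodable families fall short of the bound by a factor that grows with the dimension.
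\end{abstract}

\section{Introduction}

Let $\Lambda\subset\mathbb{R}^n$ be a full-rank lattice with minimum distance $\lambda_1(\Lambda)$, and put
$$
G(\Lambda)=\sqrt{\frac{n}{2\pi\e}}\,\det(\Lambda)^{1/n}.
$$
Minkowski's theorem gives $\lambda_1(\Lambda)\le(2+o(1))G(\Lambda)$. The Minkowski--Hlawka theorem gives lattices with $\lambda_1(\Lambda)\ge(1-o(1))G(\Lambda)$, that is, with packing density at least $2^{-n-o(n)}$ \cite{SPLAG}. Its later improvements, including that of Klartag \cite{Klartag}, gain polynomial factors in the density, and so do not change this ratio. Rush \cite{Rush} and Loeliger \cite{Loeliger} reached the bound by lifting linear codes over prime fields, but no efficient decoder is known for such unstructured lattices. A basic question is how dense a lattice can be if every error shorter than its packing radius $\lambda_1/2$ must be corrected in polynomial time.

Micciancio and Nicolosi \cite{MN} decoded the Barnes--Wall lattices, for which $G/\lambda_1$ has order $n^{1/4}$. Ducas and Pierrot \cite{DP} reduced the gap to $O(\log n)$ using discrete logarithms. Mook and Peikert \cite{MP} obtained $O(\sqrt{\log n})$ for the BCH lattices of Barnes and Sloane \cite{BS}. Kirshanova and Malygina \cite{KM} used algebraic geometry codes to obtain $(\log n)^{\eta+o(1)}$ for any $\eta>0$, the smallest published gap known to us. These works leave open whether the gap can be bounded, and whether the Minkowski--Hlawka bound itself can be attained. Polar lattices \cite{Polar} address the different problem of random noise.

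In this paper, we answer both questions affirmatively. For each fixed $\varepsilon>0$ we sample, in polynomial time, a lattice that with high probability satisfies
\begin{equation}\label{eq:intro1}
\lambda_1(\Lambda)\ge(1-\varepsilon)\,G(\Lambda),
\end{equation}
and for which all the lattice points within distance
\begin{equation}\label{eq:intro2}
\rho\ge(1-\varepsilon)\,\e^{-1/2}\,\lambda_1(\Lambda)
\end{equation}
of any given point can be listed in polynomial time (Theorem \ref{thm:random}). Since $\e^{-1/2}>0.6$, this includes decoding up to the packing radius. We also give a deterministic construction with packing density at least $2^{-1.722n}$ that is list decodable almost up to its minimum distance (Theorem \ref{thm:explicit}). For comparison, the constructive lattices of Litsyn and Tsfasman \cite{LT} have density about $2^{-2.30n}$. The function field lattices of Rosenbloom and Tsfasman \cite{RT} reach about $2^{-1.39n}$, but we know of no efficient decoder for them.

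Our starting point is the method of Presman \textit{et al.} \cite{Presman} for designing polarization kernels. They decompose a short block into nested sub-codes, decide on one sub-code at a time, and measure the decomposition by its partial distances. They also study the distance distributions at all the levels together, and not only the minimum distances. We apply this method to the Euclidean weight, in blocks of length $O(\log n)$. The partial distances determine the decoding radius, and a count over all the levels shows that the minimum distance of a random construction is larger by the factor $\sqrt{\e}$.

Several other ideas are borrowed from coding in the Hamming metric. Protecting each level by its own outer code is the generalized concatenation of Blokh and Zyablov \cite{BZ}, and our level-by-level list decoder follows Guruswami and Rudra \cite{GRmulti}. Thommesen \cite{Thommesen} showed that independent random inner codes can bring a concatenated code to the Gilbert--Varshamov bound. Guruswami and Indyk \cite{GI} combined this with list decoding to decode such binary codes up to half their distance, at very low rates. Theorem \ref{thm:random} is a Euclidean counterpart of their result. The new point is that one choice of outer redundancies both attains the Minkowski--Hlawka bound and carries the decoder past the packing radius.

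Section \ref{sec:prelim} defines the decompositions and fixes the parameters. In Section \ref{sec:bounds} we bound the partial distances and the list sizes of a decomposition. In Section \ref{sec:codes} we combine decompositions into long codes over a prime field, and in Section \ref{sec:lattices} we lift these codes to lattices. Two auxiliary lemmas on classical codes are proved in the appendix.

\section{Preliminaries}\label{sec:prelim}

We write $[N]=\{1,\dots,N\}$, and vectors appear in bold. Let $p$ be an odd prime. The \emph{weight} $\wt({\bf z})$ of ${\bf z}\in\F_p^d$ is the squared Euclidean norm of its integer representative with entries in $(-p/2,p/2)$. Thus $\wt({\bf x}\bmod p)\le\|{\bf x}\|^2$ for every ${\bf x}\in\Z^d$.

\begin{definition}
A decomposition of $\F_p^m$ with $J$ levels of width $a$ is a sequence of linear maps $h_1,\dots,h_J:\F_p^m\to\F_p^a$. Its sub-codes of level $j$ are the sets
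$$
T_j^{(c_1,\dots,c_j)}=\left\{{\bf z}\in\F_p^m \,\middle|\, h_1({\bf z})=c_1,\dots,h_j({\bf z})=c_j\right\}.
$$
Its $j$-th partial distance is
$$
D^{(j)}=\min\left\{\wt({\bf z}) \,\middle|\, h_1({\bf z})=\dots=h_{j-1}({\bf z})=0,\ h_j({\bf z})\ne0\right\},
$$
where the minimum of the empty set is $\infty$. A random decomposition has independent, uniformly distributed maps $h_j$.
\end{definition}

\begin{example}
Take $p=5$, $m=2$, $h_1({\bf z})=z_1+2z_2$ and $h_2({\bf z})=z_2$. The first level splits $\F_5^2$ into the five cosets of $\{(0,0),\pm(1,2),\pm(2,-1)\}$. The second level splits each coset into single words. Here $D^{(1)}=1$ and $D^{(2)}=5$.
\end{example}

From now on, $p$ is a large prime that does not depend on $n$, and $n$ is large in terms of $p$. We write $o(1)$ for a quantity that becomes arbitrarily small when first $p$, and then $n$, is taken large enough. The degree of a polynomial running time may depend on $p$. Put
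$$
M=\lceil(\ln p)^2\rceil,\qquad J=2M,\qquad j_0=\lceil M/2\rceil,\qquad \tau=\frac{2\ln p}{M},\qquad \kappa=\frac1p .
$$
Fix a rational number $\gamma$ between $2\pi\e^{1+2\tau}$ and $2\pi\e^{1+3\tau}$, and define
\begin{equation}\label{eq:theta}
\theta_j=\frac{\e^{\tau(j-2)}}{\gamma},\qquad s=\theta_{j_0}.
\end{equation}
The numbers $\theta_j$ are the target partial distances per coordinate, and $s$ is the squared error per coordinate that will be corrected. They are algebraic constants, so the comparisons in our algorithms can be made exactly. We have $\tau=o(1)$ and $s=\Theta(p)$. Hence we may assume that
\begin{equation}\label{eq:large}
\frac1p\le\tau\le\frac12,\qquad \frac{1}{2\sqrt s}\le\tau,\qquad \e^{-\tau}+\kappa<1 .
\end{equation}

\begin{lemma}\label{lem:ball}
If $\theta\ge s$, then at most $(\gamma\theta)^{d/2}$ words of $\F_p^d$ have weight at most $\theta d$.
\end{lemma}
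\proof
The unit cubes centered at their representatives have disjoint interiors and lie in a ball of radius $(\sqrt\theta+1/2)\sqrt d$. The unit ball has volume at most $(2\pi\e/d)^{d/2}$. So the number of words is at most $(2\pi\e)^{d/2}(\sqrt\theta+1/2)^d$. By (\ref{eq:large}), $\sqrt\theta+1/2\le\e^{\tau}\sqrt\theta$. \qed

Our outer codes are the folded Reed--Solomon codes of Guruswami and Rudra \cite{GRfold}. The appendix proves the following form of their properties by the method of Guruswami and Wang \cite{GW}.

\begin{lemma}\label{lem:frs}
Let $L\ge1$ and $0<\kappa<1$, and put $t=\lceil4L/\kappa\rceil$ and $u=\lceil4t/\kappa\rceil$. Let $Q>uN$ be a prime power and let $\kappa N\le r<N$ be an integer. There is an $\F_Q$-linear code $C\subset(\F_Q^u)^N$, constructible in time polynomial in $Q$, with the following properties.

(i) For any $w$ positions, the number of codewords that vanish outside them is $Q^{u\max\{0,w-r\}}$.

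(ii) Given sets $S_1,\dots,S_N\subset\F_Q^u$ of size at most $L$, one can compute in time $Q^{O(t)}$ a list of at most $Q^t$ codewords. The list contains every ${\bf c}\in C$ such that $c_i\in S_i$ for all but at most $r-\kappa N$ indices $i$.
\end{lemma}

We call $r$ the \emph{redundancy} of $C$. By (i), every non-zero codeword has more than $r$ non-zero symbols. We use the lemma with $L=p^M$ and $\kappa=1/p$, so $t$ and $u$ depend only on $p$. The remaining parameters are
$$
b=\lceil3\log_pn\rceil,\quad Q=p^b,\quad a=ub,\quad m=Ma,\quad N=\left\lfloor\frac{n-1}{m}\right\rfloor,\quad n'=mN .
$$
We identify $\F_p^a$ with $\F_Q^u$ by an $\F_p$-linear isomorphism. Note that $m=O(\log n)$, that $Q>uN$, and that
\begin{equation}\label{eq:pa}
p^a=\e^{\tau m/2}\ge n^3 .
\end{equation}

\section{Bounds on Partial Distances and List Sizes}\label{sec:bounds}

The decoder needs every sub-code to have few words in any ball of the appropriate radius.

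\begin{definition}\label{def:good}
A decomposition of $\F_p^m$ with $J$ levels of width $a$ is good if the following hold.

(a) Only the zero word is annihilated by all of $h_1,\dots,h_J$.

(b) $D^{(j)}>\theta_jm$ for $j_0<j\le J$.

(c) For $j_0<j\le J$ and every ${\bf y}\in\F_p^m$, each sub-code of level $j-1$ has at most $p^M$ words ${\bf z}$ with $\wt({\bf y}-{\bf z})\le\theta_jm$.
\end{definition}

\begin{proposition}\label{prop:good}
A random decomposition is good with probability at least $1-(2J+1)n^{-3}$. A good decomposition can also be found deterministically in polynomial time.
\end{proposition}
\proof
For $j>j_0$, let $B_j$ be the set of words of weight at most $\theta_jm$. By Lemma \ref{lem:ball}, (\ref{eq:theta}) and (\ref{eq:pa}), we have $|B_j|\le p^{a(j-2)}$. A fixed set of $d$ linearly independent words is annihilated by $k$ random maps with probability $p^{-akd}$. We count witnesses to the failure of each condition.

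A witness against (a) is a non-zero word annihilated by all $J$ maps. Their expected number is at most $p^mp^{-aJ}=p^{-m}$.

A witness against (b) at level $j$ is a non-zero word of $B_j$ annihilated by $h_1,\dots,h_{j-1}$. Their expected number is at most $p^{a(j-2)}p^{-a(j-1)}=p^{-a}$.

For (c) we use the argument of Zyablov and Pinsker \cite{ZP}. If it fails at level $j$, then more than $p^M$ words ${\bf y}-{\bf z}$ of $B_j$ have the same images under $h_1,\dots,h_{j-1}$. Their affine span has dimension at least $M+1$. So there are ${\bf v}_0,\dots,{\bf v}_{M+1}\in B_j$ such that the $M+1$ differences ${\bf v}_k-{\bf v}_0$, $k\ge1$, are linearly independent and are annihilated by these maps. The expected number of such tuples is at most
$$
p^m\left(p^{a(j-2)}\,p^{-a(j-1)}\right)^{M+1}=p^{-a}.
$$
The total is at most $(2J+1)p^{-a}$, and (\ref{eq:pa}) gives the first statement.

For the second, fix the $aJ$ rows of the matrices $h_1,\dots,h_J$ one at a time. There are $p^{O(m)}$ potential witnesses, which is polynomial in $n$. Given the rows fixed so far, the probability that one of them is realized is either zero or an easily computed power of $p$. At each step, try all $p^m$ values of the next row, and keep one that does not increase the conditional expected number of witnesses. This expectation starts below $1$, so no witness remains at the end. \qed

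\section{Designing Codes by Decompositions}\label{sec:codes}

If an error has total weight $sn'$, then at most a fraction $s/\theta_j$ of its $N$ blocks have weight above $\theta_jm$. We give level $j$ slightly more redundancy than this. Put
\begin{equation}\label{eq:rj}
r_j=N\quad(j\le j_0),\qquad r_j=\left\lceil\left(\frac{s}{\theta_j}+\kappa\right)N\right\rceil\quad(j_0<j\le J).
\end{equation}
Here $s/\theta_j=\e^{-\tau(j-j_0)}$, so $r_j<N$ for $j>j_0$ by (\ref{eq:large}). Let $C_j\subset(\F_p^a)^N$ be the zero code for $j\le j_0$, and the code of Lemma \ref{lem:frs} with redundancy $r_j$ for $j>j_0$. Part (i) of that lemma holds for the zero code too.

\begin{definition}\label{def:code}
For each $i\in[N]$, let $h_{i,1},\dots,h_{i,J}$ be a decomposition of $\F_p^m$. For a word ${\bf z}=({\bf z}_1,\dots,{\bf z}_N)\in(\F_p^m)^N$, put
$$
{\bf c}_j({\bf z})=\big(h_{1,j}({\bf z}_1),\dots,h_{N,j}({\bf z}_N)\big).
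$$
The code induced by these decompositions is the linear code
$$
\C=\left\{{\bf z}\in\F_p^{n'} \,\middle|\, {\bf c}_j({\bf z})\in C_j\text{ for all }j\in[J]\right\}.
$$
\end{definition}

\begin{lemma}\label{lem:size}
The index $I$ of $\C$ in $\F_p^{n'}$ satisfies $I^{2/n'}\le(1+o(1))\,2\pi\e\cdot\e s$.
\end{lemma}
\proof
We have $I\le p^{a\sum_jr_j}$. Since $\sum_{k\ge1}\e^{-\tau k}\le1/\tau$, it follows from (\ref{eq:pa}) and (\ref{eq:rj}) that
$$
\frac{2}{n'}\ln I\le\frac{\tau}{N}\sum_{j=1}^Jr_j\le\tau j_0+1+\tau J\left(\kappa+\frac1N\right).
$$
Now $\tau j_0=\ln(\gamma s)+2\tau$ and $\tau J=4\ln p$. The right-hand side is therefore $\ln(\gamma\e s)+o(1)$, and $\gamma=(1+o(1))2\pi\e$. \qed

\begin{proposition}\label{prop:decode}
Suppose that all $N$ decompositions are good.

(i) Every non-zero word of $\C$ has weight greater than $sn'$.

(ii) Given ${\bf y}\in\F_p^{n'}$, all ${\bf z}\in\C$ with $\wt({\bf y}-{\bf z})\le sn'$ can be listed in polynomial time.
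\end{proposition}
\proof
(i) Let ${\bf z}\in\C$ be non-zero. By (a), there is a least $j$ with ${\bf c}_j({\bf z})\ne{\bf 0}$, and necessarily $j>j_0$. This word has more than $r_j$ non-zero symbols. By (b), each corresponding block of ${\bf z}$ has weight greater than $\theta_jm$. Hence $\wt({\bf z})>r_j\theta_jm\ge sn'$.

(ii) We keep a list of candidates for $({\bf c}_1({\bf z}),\dots,{\bf c}_j({\bf z}))$. For $j=j_0$ it consists of the zero sequence. Let $({\bf c}_1,\dots,{\bf c}_{j-1})$ be a candidate. In each block $i$ it specifies a sub-code $T$ of level $j-1$. By scanning $\F_p^m$, compute
$$
S_i=\left\{h_{i,j}({\bf v}) \,\middle|\, {\bf v}\in T,\ \wt({\bf y}_i-{\bf v})\le\theta_jm\right\}.
$$
By (c), $|S_i|\le p^M=L$. Apply Lemma \ref{lem:frs}(ii) to these sets and $C_j$, and extend the candidate by each codeword returned.

Suppose that ${\bf z}\in\C$ satisfies $\wt({\bf y}-{\bf z})\le sn'$ and that the candidate belongs to ${\bf z}$. Then $h_{i,j}({\bf z}_i)\in S_i$ unless $\wt({\bf y}_i-{\bf z}_i)>\theta_jm$. There are at most $(s/\theta_j)N\le r_j-\kappa N$ such blocks, so ${\bf c}_j({\bf z})$ is returned. By induction, the full sequence of ${\bf z}$ is on the final list.

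By (a), a full sequence belongs to at most one word, which is found by linear algebra. We output this word if it is close enough to ${\bf y}$. There are never more than $Q^{tJ}$ candidates, and both $Q^{tJ}$ and $p^m$ are polynomial in $n$. \qed

Part (i) uses only the first level at which a word is non-zero. When the blocks are decomposed independently, the later levels exclude many more words. With the redundancies (\ref{eq:rj}), the gain is a factor of $\e$ in weight, however many blocks the word occupies.

\begin{proposition}\label{prop:distance}
Let $s\le D\le\e^{1-\tau}s$, and let the $N$ decompositions be independent and random. With probability at least $1-2n^{-2}$, every non-zero word of $\C$ has weight greater than $Dn'$.
\end{proposition}
\proof
Fix a word ${\bf z}$ with exactly $w\ge1$ non-zero blocks. The words ${\bf c}_1({\bf z}),\dots,{\bf c}_J({\bf z})$ are independent, and each is uniform among the words that vanish outside these $w$ positions. By Lemma \ref{lem:frs}(i) and (\ref{eq:pa}),
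\begin{equation}\label{eq:prob}
\Pr({\bf z}\in\C)=\prod_{j=1}^Jp^{-a\min\{w,r_j\}}=\exp\left(-\frac{wm}{2}\cdot\tau\sum_{j=1}^J\min\left\{1,\frac{r_j}{w}\right\}\right).
\end{equation}
Let $A_w$ be the expected number of codewords of weight at most $Dn'$ with exactly $w$ non-zero blocks. We show that $A_w\le n^{-2w}$.

Suppose first that $w\le\kappa N$. Then $w\le r_j$ for all $j$, and (\ref{eq:prob}) equals $p^{-aJw}=p^{-2mw}$. There are at most $N^wp^{mw}$ words to consider, so $A_w\le(Np^{-m})^w\le n^{-2w}$.

Now let $\varphi=w/N>\kappa$. Put
$$
x_0=j_0+\frac1\tau\ln\frac1\varphi,\qquad f(x)=\min\left\{1,\e^{-\tau(x-x_0)}\right\}.
$$
By (\ref{eq:rj}), $\min\{1,r_j/w\}\ge f(j)$ for all $j\in[J]$. Since $J-j_0\ge M$ and $\e^{\tau M}=p^2$,
$$
\e^{-\tau(J-x_0)}=\frac{\e^{-\tau(J-j_0)}}{\varphi}\le\frac{p^{-2}}{\kappa}=\frac1p .
$$
In particular, $1\le x_0\le J$. The function $f$ is non-increasing, so
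$$
\tau\sum_{j=1}^Jf(j)\ge\tau\int_1^Jf(x)\,dx=\tau(x_0-1)+1-\e^{-\tau(J-x_0)}\ge\ln\frac{\gamma\e s}{\varphi}+\tau-\frac1p .
$$
The last step uses $\tau j_0=\ln(\gamma s)+2\tau$. As $\tau\ge1/p$, the probability (\ref{eq:prob}) is at most $(\gamma\e s/\varphi)^{-wm/2}$.

Next, $Dn'=(D/\varphi)wm$ and $D/\varphi\ge s$. By Lemma \ref{lem:ball}, at most $(\gamma D/\varphi)^{wm/2}$ words of weight at most $Dn'$ are supported on $w$ given blocks. The factors $\gamma/\varphi$ cancel, and (\ref{eq:pa}) gives
$$
A_w\le N^w\left(\frac{D}{\e s}\right)^{wm/2}\le\left(N\e^{-\tau m/2}\right)^w\le n^{-2w}.
$$
Summing over $w\ge1$ completes the proof. \qed

\section{Designing Lattices by Lifting Codes}\label{sec:lattices}

The inverse image of $\C$ in $\Z^{n'}$ contains the short vectors of $p\Z^{n'}$. We remove them by intersecting with a second lattice, of small index. It is built from binary codes, as in Construction D$'$ of Barnes and Sloane \cite{BS}. The codes are supplied by the next lemma, which is proved in the appendix.

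\begin{lemma}\label{lem:binary}
There are absolute constants $\alpha_0>0$ and $c_0$ such that the following holds for all large $d$ and all $1/d\le\alpha\le\alpha_0$. One can construct a binary matrix $H$ with $d$ columns and at most $c_0\alpha^{1/3}d$ rows, such that any ${\bf v}\in\F_2^d$ with at most $\alpha d$ non-zero entries can be recovered from $H{\bf v}$. The construction and the recovery are deterministic, and their time is polynomial in $d$, uniformly in $\alpha$.
\end{lemma}

\begin{lemma}\label{lem:K}
For $0<\delta\le\alpha_0/4$ and large $d$, one can construct in polynomial time a lattice $K\subset\Z^d$ whose index is a power of two and is at most $2^{O(\delta^{1/3})d}$, with the following property. Any ${\bf v}\in\Z^d$ with $\|{\bf v}\|^2\le\delta d$ can be recovered in polynomial time from any element of ${\bf v}+K$. In particular, the only such vector in $K$ is zero.
\end{lemma}
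\proof
Put $\beta_k=4^{1-k}\delta$, and let $A\ge0$ be the least integer with $\beta_Ad<1$. For $0\le k<A$, let $H_k$ be the matrix of Lemma \ref{lem:binary} for $\alpha=\beta_k$, viewed as a $0/1$ integer matrix. Define
$$
K=\left\{{\bf x}\in\Z^d \,\middle|\, H_k{\bf x}\equiv{\bf 0}\pmod{2^{k+1}}\text{ for }0\le k<A\right\}.
$$
The index is a power of two, with exponent at most $\sum_k(k+1)c_0\beta_k^{1/3}d=O(\delta^{1/3})d$.

An element of ${\bf v}+K$ gives $H_k{\bf v}\bmod2^{k+1}$ for every $k<A$. Let ${\bf v}^{(k)}$ be the representative of ${\bf v}\bmod2^k$ with entries in $(-2^{k-1},2^{k-1}]$, so that ${\bf v}^{(0)}={\bf 0}$. Write ${\bf v}={\bf v}^{(k)}+2^k{\bf w}$. If $w_i\ne0$ then $|v_i|\ge2^{k-1}$, so ${\bf w}$ has at most $\beta_kd$ non-zero entries.

Suppose that $k<A$ and that ${\bf v}^{(k)}$ is known. Then we know
$$
H_k{\bf w}\equiv2^{-k}\left(H_k{\bf v}-H_k{\bf v}^{(k)}\right)\pmod2 .
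$$
Lemma \ref{lem:binary} gives ${\bf w}\bmod2$, and hence ${\bf v}^{(k+1)}$. For $k=A$ we have ${\bf w}={\bf 0}$, so ${\bf v}={\bf v}^{(A)}$. \qed

\begin{remark}
Rounding a real vector to $\Z^d$ at most doubles its distance from any integer vector. So $K$ is already decodable up to a constant multiple of $G(K)$, although the constant is poor. The decompositions are needed to reach the Minkowski--Hlawka constant.
\end{remark}

Let $K\subset\Z^{n'}$ be the lattice of Lemma \ref{lem:K} for $\delta=4s/p^2=O(1/p)$. Since its index is prime to $p$, multiplication by $p$ is invertible on $\Z^{n'}/K$. For $s\le D\le4s$, define
\begin{equation}\label{eq:lattice}
\Lambda'=\left\{{\bf x}\in K \,\middle|\, {\bf x}\bmod p\in\C\right\},\qquad\lambda=\left\lfloor\sqrt{Dn'}\right\rfloor,\qquad\Lambda=\Lambda'\oplus\lambda\Z^{n-n'}.
\end{equation}
The last summand has dimension between $1$ and $m$. It brings the dimension to $n$ and fixes the exact minimum distance. The lattice $\Lambda'$ is given by explicit linear congruences, so a basis of $\Lambda$ can be computed in polynomial time by Hermite normal form.

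\begin{proposition}\label{prop:lift}
Suppose that all the decompositions are good, and that every non-zero word of $\C$ has weight greater than $Dn'$. Then

(i) $\lambda_1(\Lambda)=\lambda=(1-o(1))\sqrt{Dn}$.

(ii) $G(\Lambda)\le(1+o(1))\sqrt{\e sn}$.

(iii) Given ${\bf y}\in\mathbb{Q}^n$, all the points of $\Lambda$ within distance
$$
\rho=\left(\sqrt s-\tfrac12\right)\sqrt{n'}=(1-o(1))\sqrt{sn}
$$
of ${\bf y}$ can be listed in time polynomial in the length of the input.
\end{proposition}
\proof
(i) Let ${\bf x}\in\Lambda'$ satisfy $\|{\bf x}\|^2\le Dn'$. Then ${\bf x}\bmod p$ is a codeword of weight at most $Dn'$, so it is zero. Thus ${\bf x}=p{\bf v}$ with ${\bf v}\in K$ and $\|{\bf v}\|^2\le Dn'/p^2\le\delta n'$. By Lemma \ref{lem:K}, ${\bf v}={\bf 0}$. So $\lambda_1(\Lambda')>\lambda$, and the last summand attains $\lambda$.

(ii) We have $\det\Lambda\le I\cdot[\Z^{n'}:K]\cdot\lambda^m$. The second factor is $2^{O(p^{-1/3})n}$ and the third is $\exp(O(\log^2n))$. Lemma \ref{lem:size} now gives $\det(\Lambda)^{2/n}\le(1+o(1))\,2\pi\e\cdot\e s$.

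(iii) Since $\rho<\lambda$, each of the last $n-n'$ coordinates has at most two possible values. This gives at most $2^m$ combinations, which is polynomial in $n$. It therefore suffices to decode $\Lambda'$.

Round the first $n'$ coordinates of ${\bf y}$ to obtain ${\bf y}'\in\Z^{n'}$. This moves them by at most $\sqrt{n'}/2$. If ${\bf x}\in\Lambda'$ is within distance $\rho$ of these coordinates, then ${\bf d}={\bf y}'-{\bf x}$ satisfies $\|{\bf d}\|^2\le sn'$. Hence ${\bf x}\bmod p$ is on the list that Proposition \ref{prop:decode}(ii) produces from ${\bf y}'\bmod p$.

From this entry of the list we obtain the representative ${\bf d}_0$ of ${\bf d}\bmod p$ with entries in $(-p/2,p/2)$. Write ${\bf d}={\bf d}_0+p{\bf v}$. No entry of ${\bf d}_0$ exceeds the corresponding entry of ${\bf d}$ in absolute value. Therefore
$$
\|{\bf v}\|^2\le\frac{4\|{\bf d}\|^2}{p^2}\le\delta n'.
$$
Since ${\bf x}\in K$, we have $p{\bf v}\in{\bf y}'-{\bf d}_0+K$. Multiplying by the inverse of $p$ modulo the index of $K$ gives an element of ${\bf v}+K$. Lemma \ref{lem:K} recovers ${\bf v}$, and thus ${\bf x}$.

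We run this procedure on every entry of the list and append each combination of the last coordinates. We keep the results that lie in $\Lambda$ within distance $\rho$ of ${\bf y}$. \qed

We can now state the main results. In both, the decoder is deterministic and is given the decompositions that define the lattice.

\begin{theorem}\label{thm:random}
For every $0<\varepsilon\le1/10$ there is a randomized algorithm that, for all large $n$, outputs in time polynomial in $n$ a lattice $\Lambda\subset\Z^n$. With probability at least $1-1/n$, the following hold.

(i) $\lambda_1(\Lambda)\ge(1-\varepsilon)\,G(\Lambda)$.

(ii) For every ${\bf y}\in\mathbb{Q}^n$, all the lattice points within distance $(1-\varepsilon)\,\e^{-1/2}\max\{\lambda_1(\Lambda),G(\Lambda)\}$ of ${\bf y}$ can be listed in polynomial time.

\noindent In particular, every error shorter than $\lambda_1(\Lambda)/2$ is corrected in polynomial time.
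\end{theorem}
\proof
Choose the $N$ decompositions independently at random. Fix a rational $D$ between $\e^{1-2\tau}s$ and $\e^{1-\tau}s$, so that $s\le D\le4s$, and define $\Lambda$ by (\ref{eq:lattice}). By Propositions \ref{prop:good} and \ref{prop:distance}, the hypotheses of Proposition \ref{prop:lift} fail with probability at most
$$
N(2J+1)n^{-3}+2n^{-2}\le1/n .
$$
When they hold,
$$
\lambda_1(\Lambda)=(1-o(1))\sqrt{\e sn},\qquad G(\Lambda)\le(1+o(1))\sqrt{\e sn},\qquad\rho=(1-o(1))\sqrt{sn}.
$$
Taking $p$ large in terms of $\varepsilon$ gives (i) and (ii). Finally, $0.9\,\e^{-1/2}>1/2$, so the transmitted point is on the list and is the entry nearest to ${\bf y}$. \qed

\begin{theorem}\label{thm:explicit}
For every $0<\varepsilon\le1/10$ there is a deterministic algorithm that, for all large $n$, outputs in time polynomial in $n$ a lattice $\Lambda\subset\Z^n$ with
$$
\lambda_1(\Lambda)\ge(1-\varepsilon)\,\e^{-1/2}\,G(\Lambda).
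$$
For every ${\bf y}\in\mathbb{Q}^n$, all the lattice points within distance $(1-\varepsilon)\lambda_1(\Lambda)$ of ${\bf y}$ can be listed in polynomial time.
\end{theorem}
\proof
Find one good decomposition by Proposition \ref{prop:good} and use it in every block. By Proposition \ref{prop:decode}(i), we may apply Proposition \ref{prop:lift} with $D=s$. Both $\lambda_1(\Lambda)$ and $\rho$ are then $(1-o(1))\sqrt{sn}$, while $G(\Lambda)\le(1+o(1))\sqrt{\e sn}$. \qed

The packing density of $\Lambda$ is $(\lambda_1/2G)^n$, up to a factor polynomial in $n$. Since $\log_2(2\sqrt\e)<1.7214$, Theorem \ref{thm:explicit} gives density at least $2^{-1.722n}$ when $\varepsilon$ is small.

\section{Summary and Conclusions}

We have shown that polynomial-time decoding up to the packing radius is compatible with the Minkowski--Hlawka bound, up to a factor $1-\varepsilon$ in the minimum distance. The reason is that the same chain of sub-codes gives minimum distance about $G$ and list decoding radius about $G/\sqrt\e$, and $\sqrt\e<2$. Table \ref{tbl:summary} compares the results with earlier ones.

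\begin{table}[ht]
\centering
\begin{tabular}{|l|c|c|}
\hline
Family & Minimum distance$/G$ & Decoding radius$/G$\\
\hline
Barnes--Wall \cite{MN} & $\Omega(n^{-1/4})$ & $\Omega(n^{-1/4})$\\
Discrete logarithm \cite{DP} & $\Omega(1/\log n)$ & $\Omega(1/\log n)$\\
BCH \cite{MP} & $\Omega(1/\sqrt{\log n})$ & $\Omega(1/\sqrt{\log n})$\\
Algebraic geometry \cite{KM} & $(\log n)^{-\eta-o(1)}$ & $(\log n)^{-\eta-o(1)}$\\
\hline
Theorem \ref{thm:explicit} (deterministic) & $\e^{-1/2}-\varepsilon$ & $\e^{-1/2}-\varepsilon$ (list)\\
Theorem \ref{thm:random} (randomized) & $1-\varepsilon$ & $\e^{-1/2}-\varepsilon$ (list)\\
\hline
\end{tabular}
\caption{Guarantees for lattices with polynomial-time worst-case decoders. The constants $\eta,\varepsilon>0$ are arbitrary. The last two families are also uniquely decodable up to half their minimum distance.}\label{tbl:summary}
\end{table}

The results have three limitations. First, the degree of the running time grows very quickly as $\varepsilon\to0$, so the construction is not practical. Second, one can check in polynomial time that the sampled decompositions are good, and this certifies the list decoder, but we cannot certify the minimum distance in Theorem \ref{thm:random}. Third, the duals of our lattices contain $\Z^n$ and so have short vectors. The question of Ducas and van Woerden \cite{DvW}, which asks for an efficiently decodable dense lattice whose dual is also dense, is therefore not answered here. It would also be interesting to raise the list decoding radius from $G/\sqrt\e$ towards $G$.

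\section*{Appendix}

This appendix proves the two lemmas on classical codes.

\subsubsection*{Proof of Lemma \ref{lem:frs}}

Let $\omega$ generate $\F_Q^*$, and put $k=u(N-r)$. The codeword of a polynomial $f$ of degree less than $k$ has $i$-th symbol
$$
\left(f(\omega^{u(i-1)}),f(\omega^{u(i-1)+1}),\dots,f(\omega^{ui-1})\right).
$$
The $uN$ evaluation points are distinct. Vanishing outside $w$ positions prescribes $u(N-w)$ roots of $f$, which leaves a space of dimension $\max\{0,u(w-r)\}$. This proves (i).

For (ii), put $\Delta=\lfloor LNu/t\rfloor\le\kappa Nu/4$. We seek polynomials $A_0,\dots,A_t$, not all zero, with $\deg A_0<\Delta+k$ and $\deg A_v\le\Delta$ for $v\ge1$, such that
$$
A_0(\omega^{u(i-1)+l})+\sum_{v=1}^tA_v(\omega^{u(i-1)+l})\,\sigma_{l+v-1}=0
$$
for all $i\in[N]$, all $(\sigma_0,\dots,\sigma_{u-1})\in S_i$ and all $0\le l\le u-t$. There are at most $LNu<t(\Delta+1)$ homogeneous linear conditions, so a solution exists and is found by linear algebra.

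Suppose that the codeword of $f$ satisfies $c_i\in S_i$ for at least $N-r+\kappa N$ indices. The polynomial
$$
R(X)=A_0(X)+\sum_{v=1}^tA_v(X)f(\omega^{v-1}X)
$$
has degree less than $\Delta+k$. Since $N-r+\kappa N\le N$ and $t\le\kappa u/4$, its number of distinct roots is at least
$$
(u-t+1)(N-r+\kappa N)\ge k+\kappa uN-tN\ge k+\Delta .
$$
Hence $R=0$, which is a system of linear equations in the coefficients of $f$.

If $A_1=\dots=A_t=0$, then $A_0\ne0$ and the system has no solution. Otherwise, consider the homogeneous equation $\sum_{v\ge1}A_v(X)g(\omega^{v-1}X)=0$. After dividing by a power of $X$, we may assume that some $A_v(0)$ with $v\ge1$ is non-zero. If the lowest term of a solution $g$ has degree $d$, then
$$
\sum_{v=1}^tA_v(0)(\omega^d)^{v-1}=0 .
$$
The elements $\omega^d$, $0\le d<k$, are distinct, so at most $t-1$ values of $d$ are possible. The homogeneous solutions therefore form a space of dimension at most $t-1$, and we can list all the solutions of $R=0$. \qed

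\subsubsection*{Proof of Lemma \ref{lem:binary}}

We use the standard polynomial-time syndrome decoders for BCH and Reed--Solomon codes \cite{MS}. Put $\ell=\lceil\log_2(d+1)\rceil$. If $\alpha\le\ell^{-2}$, take the parity check matrix of a shortened BCH code that corrects $\lfloor\alpha d\rfloor$ errors. It has at most $\alpha d\ell\le\sqrt\alpha\,d$ rows.

Otherwise, put $\beta=\sqrt\alpha>1/\ell$. Pad the word with zeros and cut it into $d'=\lceil d/\ell\rceil$ segments of length $\ell$. Greedily construct a maximal binary linear code of length $\ell$ with minimum distance greater than $2\beta\ell$. This takes time $2^{O(\ell)}$. By maximality its covering radius is at most $2\beta\ell$, so its redundancy is at most $\mathcal{H}(2\beta)\ell$, where $\mathcal{H}$ is the binary entropy function.

The vector $H{\bf v}$ has two parts. The first lists the syndromes of all the segments with respect to this short code. The second is the syndrome of the sequence of segments, viewed as elements of $\F_{2^\ell}$, with respect to a Reed--Solomon code with $2\lceil\beta d'\rceil$ checks. For small $\alpha_0$ and large $d$, the number of rows is at most
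$$
2d\,\mathcal{H}(2\beta)+4\beta d+2\ell=O(\alpha^{1/3}d).
$$

A segment with at most $\beta\ell$ non-zero entries is recovered from its own syndrome by exhaustive search. If the search fails, we guess the zero segment. At most $\alpha d/(\beta\ell)\le\beta d'$ segments have more non-zero entries than this. The guessed sequence therefore differs from the true one in at most $\beta d'$ symbols, and the Reed--Solomon syndrome corrects them. \qed

\end{document}
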